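\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\adim}{\operatorname{adim}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Optimal Dimension Exponents for Embeddings of\\ Ramanujan Graphs and Homogeneous Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{dimension at distortion~$\alpha$} of a finite metric space is the least dimension of a normed space into which it embeds with distortion~$\alpha$. For $n$-vertex expanders, and for the worst $n$-point metric space, this dimension is known to lie between $n^{c/\alpha}$ and $n^{C/\alpha}$ for constants $0<c<C$. We determine the exponent for two classes of spaces.

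First, for all fixed $\Delta\ge 3$ and $\alpha>1$, a random $\Delta$-regular graph has dimension $n^{1/(2\alpha)+o(1)}$ with high probability. For average distortion, the same formula holds for \emph{every} $\Delta$-regular Ramanujan graph. So for these graphs the optimal constant in Naor's lower bound is~$1/2$, whatever the degree. An embedding into $\ell_\infty^m$ needs the square of this dimension.

Second, for every non-integer $\alpha>1$, the largest dimension of a homogeneous metric space with at most $n$ points is $n^{1/\lfloor\alpha\rfloor}$, up to a factor $O_\alpha(\log^2 n)$. This class contains all vertex-transitive graphs and all finite groups with a left-invariant metric. On it, dimension about $n^{1/k}$ suffices for distortion $k+\varepsilon$, where Matou\v{s}ek's theorem gives $2k-1$.
\end{abstract}

\section{Introduction}

A finite metric space $(X,d)$ embeds with \emph{distortion}~$\alpha$ into a normed space $Z$ if there is a map $\Phi\colon X\to Z$ such that
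\[
d(x,y)/\alpha\le\norm{\Phi(x)-\Phi(y)}\le d(x,y)\qquad\text{for all }x,y\in X.
\]
For \emph{average distortion}~$\alpha$ we keep the right inequality, and we require the left one only after summing over all pairs. Let $\dim_\alpha(X)$ and $\adim_\alpha(X)$ be the least dimension of a normed space that admits an embedding of the first and of the second kind, respectively. The norm may depend on~$X$. Clearly $\adim_\alpha(X)\le\dim_\alpha(X)$, and the Fr\'echet embedding gives $\dim_\alpha(X)\le|X|-1$.

Johnson and Lindenstrauss~\cite{JL} asked whether dimension $O(\log n)$ suffices for all $n$-point spaces at some constant distortion. Bourgain~\cite{Bou} showed that it does not, and asked for the true order of growth. Johnson, Lindenstrauss, and Schechtman~\cite{JLS} proved an upper bound $n^{O(1/\alpha)}$. Matou\v{s}ek~\cite{Mat92,Mat96} lowered the constant in the exponent: for every integer $k\ge1$, every $n$-point space embeds with distortion $2k-1$ into $\ell_\infty^m$ with $m=O(kn^{1/k}\log n)$. The resulting exponent is roughly $2/\alpha$.

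In the other direction, Arias-de-Reyna and Rodr\'iguez-Piazza~\cite{AR} showed that linear dimension can be necessary when $\alpha<2$. Matou\v{s}ek~\cite{Mat96} obtained a lower bound $n^{\Omega(1/\alpha)}$ by counting sign patterns of polynomials associated with dense graphs of large girth. His argument reaches the exponent $1/\lfloor\alpha\rfloor$ if Erd\H{o}s's girth conjecture holds. Even then, a factor of about two separates the two exponents.

Expanders are the standard examples of spaces that embed badly. Linial, London, and Rabinovich~\cite{LLR} proved that bounded-degree expanders need dimension $\Omega(\alpha^{-2}\log^2n)$. Naor~\cite{Naor17} improved this to $\adim_\alpha(G)=\Omega(n^{c/\alpha})$, where $c>0$ depends on the degree and on the spectral gap; see also~\cite{Naor18,Naor21}. He observed that both this bound and Matou\v{s}ek's are sharp only up to the value of the constant in the exponent. He also remarked, without pursuing it, that Ramanujan graphs should give a good value of~$c$. For distortion $\Omega(\log n)$, Altschuler and Tikhomirov~\cite{AT} determined the dimension of random regular graphs up to a constant factor. For constant distortion, we are not aware of an earlier result that identifies the exponent for any family of bounded-degree expanders.

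\paragraph{Results.}
We find the optimal constant in Naor's theorem for Ramanujan graphs and random regular graphs, and we close the gap between Matou\v{s}ek's two exponents for homogeneous spaces.

In Section~\ref{sec:ramanujan}, we show that Ramanujan graphs of any fixed degree $\Delta\ge3$ satisfy $\adim_\alpha(G)=n^{1/(2\alpha)+o(1)}$ for every $\alpha>1$ (Theorem~\ref{thm:ramanujan}). For random $\Delta$-regular graphs, the same formula also holds for $\dim_\alpha$ (Corollary~\ref{cor:random}). In particular, such a graph embeds with any fixed distortion $1+\varepsilon$ in dimension at most $\sqrt n$. We also show that $\ell_\infty^m$ requires $m\ge n^{1/\alpha-o(1)}$ (Theorem~\ref{thm:linfty}), so the choice of the norm is essential.

In Section~\ref{sec:homogeneous}, we consider \emph{homogeneous} spaces, that is, spaces whose isometry group acts transitively. For non-integer $\alpha>1$, the largest value of $\dim_\alpha$ over these spaces is $n^{1/\lfloor\alpha\rfloor}$ up to logarithmic factors (Theorem~\ref{thm:homogeneous}). The upper bound needs only that balls of equal radius have comparable sizes (Lemma~\ref{lem:balanced}). The lower bound comes from explicit Cayley graphs and does not use the girth conjecture (Lemma~\ref{lem:cayley}). We do not determine the worst-case exponent over \emph{all} metric spaces; that problem remains open.

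Both upper bounds use the same construction. To separate two points $u$ and $v$, we take a function with a positive bump near $u$ and a negative bump near~$v$. If each point lies under few bumps, then a space of low dimension contains good approximations of all differences of two bumps. Each pair can therefore use two bumps at about the price of one, which accounts for the gain of a factor two over $\ell_\infty$.

\section{Preliminaries}

Throughout, $X$ has $n\ge2$ points. Graphs are connected and carry their shortest-path metric. We write $B(x,r)=\{y\in X: d(x,y)\le r\}$, and $\bar d=n^{-2}\sum_{x,y}d(x,y)$ denotes the average distance. The \emph{cone} with center $c\in X$ and radius $R\ge0$ is the function
\[
\kappa_{c,R}(x)=\max\{0,\,R-d(x,c)\}.
\]
It is $1$-Lipschitz, and it is nonzero exactly at the points at distance less than $R$ from~$c$.

\begin{observation}\label{obs:cones}
If $R+R'\le d(c,c')$, then $\kappa_{c,R}-\kappa_{c',R'}$ is $1$-Lipschitz.
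\end{observation}
\begin{proof}
Write $\kappa,\kappa'$ for the two cones and $f=\kappa-\kappa'$. Then
\[
f(x)-f(y)=\bigl(\kappa(x)-\kappa(y)\bigr)+\bigl(\kappa'(y)-\kappa'(x)\bigr).
\]
If $\kappa(x)=0$ or $\kappa'(y)=0$, then one bracket is nonpositive and the other is at most $d(x,y)$. Otherwise,
\[
f(x)-f(y)\le\kappa(x)+\kappa'(y)\le d(c,c')-d(x,c)-d(y,c')\le d(x,y).\qedhere
\]
\end{proof}

We use the Johnson--Lindenstrauss lemma for inner products. This form follows by polarization from the usual one, applied to the normalized vectors and their negatives.

\begin{theorem}[Johnson and Lindenstrauss~\cite{JL}]\label{thm:jl}
Let $S$ be a set of at most $N$ vectors in a Euclidean space, where $N\ge2$, and let $0<\eta<1$. There is a linear map $\Pi$ into $\R^m$, with $m=O(\eta^{-2}\log N)$, such that $|\langle\Pi a,\Pi a'\rangle-\langle a,a'\rangle|\le\eta\norm{a}_2\norm{a'}_2$ for all $a,a'\in S$.
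\end{theorem}

A family of functions on $X$ is \emph{$s$-sparse} if at most $s$ of its members are nonzero at any given point. The next lemma turns such a family into an embedding. Fitting the norm to a randomly embedded space is an idea of Johnson, Lindenstrauss, and Schechtman~\cite{JLS}. The use of Theorem~\ref{thm:jl} is the standard way to bound the approximate rank of a matrix; see, e.g.,~\cite{LS}.

\begin{lemma}\label{lem:sparse}
Let $\mathcal G$ be an $s$-sparse family of $1$-Lipschitz functions on $X$, where $s\ge1$, and let $0<\varepsilon<1$. For each pair $u\ne v$, let $f_{uv}$ be a $1$-Lipschitz function of the form $g-g'$ with $g,g'\in\mathcal G\cup\{0\}$. Then there is a map $\Phi$ from $X$ into a normed space of dimension $O(s\varepsilon^{-2}\log n)$ such that, for all $u\ne v$,
\[
|f_{uv}(u)-f_{uv}(v)|-\varepsilon\, d(u,v)\ \le\ \norm{\Phi(u)-\Phi(v)}\ \le\ (1+\varepsilon)\,d(u,v).
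\]
\end{lemma}
\begin{proof}
Let $\Psi(x)=(g(x))_{g\in\mathcal G}\in\R^{\mathcal G}$. The vector $\Psi(x)-\Psi(y)$ has at most $2s$ nonzero entries, each of absolute value at most $d(x,y)$. So its Euclidean length is at most $\sqrt{2s}\,d(x,y)$. Moreover, $f_{uv}(x)=\langle e_{uv},\Psi(x)\rangle$ for a vector $e_{uv}$ of length at most~$\sqrt2$.

Apply Theorem~\ref{thm:jl} with $\eta=\varepsilon/(2\sqrt s)$ to the at most $2n^2$ vectors $e_{uv}$ and $\Psi(x)-\Psi(y)$, and put $\Phi=\Pi\circ\Psi$. The target has dimension $O(s\varepsilon^{-2}\log n)$, and for all $u\ne v$ and all $x,y$,
\begin{equation}\label{eq:jl}
\bigl|\langle\Pi e_{uv},\Phi(x)-\Phi(y)\rangle-\bigl(f_{uv}(x)-f_{uv}(y)\bigr)\bigr|\le\varepsilon\,d(x,y).
\end{equation}
Define the seminorm $\norm z=\max_{u\ne v}|\langle\Pi e_{uv},z\rangle|$ and pass to the quotient by its kernel. The upper bound follows from~\eqref{eq:jl} because every $f_{uv}$ is $1$-Lipschitz. The lower bound is the case $(x,y)=(u,v)$ of~\eqref{eq:jl}.
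\end{proof}

Our lower bounds for general norms rest on the following estimate. As in Naor's work~\cite{Naor17,Naor18}, it compares the norm with a Euclidean one and exploits that a random walk contracts in the Euclidean norm; see also de Laat and de la Salle~\cite{LdS}. We include a proof because the exact constants matter here.

\begin{lemma}\label{lem:john}
Let $T$ be a stochastic matrix indexed by $X$, with $T_{xy}=0$ whenever $d(x,y)>h$. Let $\Phi$ be a $1$-Lipschitz map from $X$ into an $m$-dimensional normed space. Suppose that $\norm{T\varphi}_2\le\lambda\norm{\varphi}_2$ whenever $\varphi$ is the composition of $\Phi$ with a linear functional. If $\rho=\bigl(\frac1n\sum_x\norm{\Phi(x)}^2\bigr)^{1/2}$ is positive, then
\[
\lambda\sqrt m\ \ge\ 1-h/\rho .
\]
\end{lemma}
\begin{proof}
By John's theorem~\cite{John}, there is a Euclidean norm $|\cdot|$ with $|z|\le\norm z\le\sqrt m\,|z|$ for all~$z$. Applying the hypothesis to the coordinates of $\Phi$ in an orthonormal basis gives
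\[
\frac1n\sum_x\norm{(T\Phi)(x)}^2\le\frac mn\sum_x|(T\Phi)(x)|^2\le\frac{m\lambda^2}n\sum_x|\Phi(x)|^2\le m\lambda^2\rho^2 .
\]
Also $\norm{\Phi(x)-(T\Phi)(x)}\le\sum_yT_{xy}\,d(x,y)\le h$ for every~$x$. Minkowski's inequality now yields $\rho\le h+\lambda\sqrt m\,\rho$.
\end{proof}

\section{Ramanujan Graphs and Random Regular Graphs}\label{sec:ramanujan}

Fix $\Delta\ge3$, and write $b=\Delta-1$ and $L=\log_bn$. A sequence of connected $\Delta$-regular graphs with $n\to\infty$ is \emph{almost Ramanujan} if all adjacency eigenvalues other than $\pm\Delta$ have absolute value at most $2\sqrt b+o(1)$. Ramanujan graphs~\cite{LPS}, bipartite or not, satisfy this without the error term. The main result of this section is the following.

\begin{theorem}\label{thm:ramanujan}
Fix $\Delta\ge3$ and $\alpha>1$. The graphs $G$ in any almost Ramanujan sequence of degree $\Delta$ satisfy
\[
\adim_\alpha(G)=n^{1/(2\alpha)+o(1)} .
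\]
If in addition $\diam(G)=(1+o(1))L$, then also $\dim_\alpha(G)=n^{1/(2\alpha)+o(1)}$.
\end{theorem}

The embedding is given by Lemma~\ref{lem:degree}, and Lemmas~\ref{lem:walk} and~\ref{lem:distances} supply the spectral estimates. We will use that a graph of maximum degree at most $\Delta$ satisfies
\begin{equation}\label{eq:moore}
|B(x,r)|\le1+\Delta\,\frac{b^{r}-1}{b-1}\le3b^r\qquad\text{for all real }r\ge0 .
\end{equation}

\begin{lemma}\label{lem:degree}
Let $G$ have maximum degree at most $\Delta$. Let $D\ge1$ be an integer, let $\beta\ge1$, and let $0<\varepsilon<1$. Then there is a $(1+\varepsilon)$-Lipschitz map $\Phi$ from $G$ into a normed space of dimension $O(\varepsilon^{-2}D\,b^{D/(2\beta)}\log n)$ such that, for all vertices $u,v$,
\[
\norm{\Phi(u)-\Phi(v)}\ge\min\{d(u,v),D\}/\beta-\varepsilon\,d(u,v).
\]
\end{lemma}
\begin{proof}
Let $\mathcal G$ consist of the cones $\kappa_{c,t/(2\beta)}$, where $c$ is a vertex and $t\in\{1,\dots,D\}$. By~\eqref{eq:moore}, this family is $3D\,b^{D/(2\beta)}$-sparse. For $u\ne v$, put
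\[
R=\min\{d(u,v),D\}/(2\beta)\qquad\text{and}\qquad f_{uv}=\kappa_{u,R}-\kappa_{v,R}.
\]
Since $2R\le d(u,v)$, Observation~\ref{obs:cones} shows that $f_{uv}$ is $1$-Lipschitz. Furthermore, $f_{uv}(u)-f_{uv}(v)=2R$. Now apply Lemma~\ref{lem:sparse}.
\end{proof}

For the lower bound we need a walk that mixes as fast as possible relative to the distance it can travel. The non-backtracking walk has this property. Its spectral analysis is classical; see, e.g.,~\cite{LP,LPS}.

\begin{lemma}\label{lem:walk}
Let $G$ be a connected $\Delta$-regular graph whose eigenvalues other than $\pm\Delta$ have absolute value at most $2\sqrt b\cosh\theta$, where $\theta\ge0$. For an integer $h\ge2$, put
\[
\lambda_h=(h+1)\,e^{h\theta}\,b^{-(h-1)/2}.
\]
\begin{enumerate}
\item[(i)] There is a symmetric stochastic matrix $T$, with $T_{xy}=0$ whenever $d(x,y)>h$, such that $\norm{T\varphi}_2\le\lambda_h\norm\varphi_2$ for all $\varphi$ of mean zero.
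\item[(ii)] If $P,Q$ are vertex sets and $d(x,y)>h$ for all $x\in P$ and $y\in Q$, then $|P|\,|Q|\le\lambda_h^2n^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be the adjacency matrix, and let $A_j$ count the non-backtracking walks of length~$j$. Then $A_1=A$, $A_2=A^2-\Delta I$, and $A_{j+1}=AA_j-bA_{j-1}$ for $j\ge2$. By induction,
\[
A_j=b^{j/2}\,U_j\Bigl(\frac{A}{2\sqrt b}\Bigr)-b^{j/2-1}\,U_{j-2}\Bigl(\frac{A}{2\sqrt b}\Bigr)\qquad(j\ge1),
\]
where $U_j$ is the Chebyshev polynomial of the second kind and $U_{-1}=0$.

A real number $t$ with $|t|\le\cosh\theta$ can be written as $(z+z^{-1})/2$ for a complex $z$ with $e^{-\theta}\le|z|\le e^\theta$. Then $|U_j(t)|=\bigl|\sum_{i=0}^jz^{j-2i}\bigr|\le(j+1)e^{j\theta}$. The matrix $W_j=A_j/(\Delta b^{j-1})$ is symmetric and stochastic. On an eigenvector of $A$ with eigenvalue different from $\pm\Delta$, it acts as a scalar of absolute value at most
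\[
\frac{(j+1)e^{j\theta}\,b^{j/2}(1+1/b)}{\Delta b^{j-1}}=(j+1)e^{j\theta}b^{-j/2}.
\]
The eigenvalue $-\Delta$ occurs only if $G$ is bipartite, and then $W_j$ acts on its eigenvector as $(-1)^j$. Hence $T=(W_h+W_{h-1})/2$ satisfies~(i).

For~(ii), split the indicator vectors into their constant and mean-zero parts. This gives
\[
0=\langle\mathbf 1_P,T\mathbf 1_Q\rangle\ge|P|\,|Q|/n-\lambda_h\sqrt{|P|\,|Q|}.\qedhere
\]
\end{proof}

In an almost Ramanujan sequence we may take $\theta=o(1)$. So for every fixed $\gamma>0$,
\begin{equation}\label{eq:lambda}
h=(\gamma+o(1))L\qquad\Longrightarrow\qquad\lambda_h^2=n^{-\gamma+o(1)} .
\end{equation}
The next lemma is known~\cite{LP}. It follows quickly from the estimates above.

\begin{lemma}\label{lem:distances}
In an almost Ramanujan sequence, $\diam(G)\le\lceil3L\rceil$ for large~$n$. Moreover, both $\bar d$ and the average of $\min\{d(u,v),\lceil L\rceil\}$ over all pairs equal $(1+o(1))L$.
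\end{lemma}
\begin{proof}
Fix $\gamma>0$ and let $h=\lceil(1+\gamma)L\rceil$. By Lemma~\ref{lem:walk}(ii) with $P=\{u\}$ and by~\eqref{eq:lambda}, at most $n^{1-\gamma+o(1)}$ vertices are at distance greater than $h$ from~$u$. For $\gamma=2$ this number is less than one, which bounds the diameter. For arbitrary $\gamma>0$ it then follows that $\bar d\le(1+\gamma+o(1))L$.

Conversely, let $0<\gamma<1$. By~\eqref{eq:moore}, at most $3n^{1-\gamma}$ vertices are within distance $(1-\gamma)L$ of~$u$. So the truncated average is at least $(1-\gamma-o(1))L$. It is also at most $\bar d$, and $\gamma$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramanujan}]
We begin with the lower bound. Let $\Phi$ embed $G$ with average distortion $\alpha$ into an $m$-dimensional normed space. After a translation, $\Phi$ has mean zero. With $\rho$ as in Lemma~\ref{lem:john}, the triangle inequality and the Cauchy--Schwarz inequality give
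\[
\frac{\bar d}{\alpha}\le\frac1{n^2}\sum_{u,v}\norm{\Phi(u)-\Phi(v)}\le2\rho .
\]
Let $h=\lfloor\bar d/(2\alpha)\rfloor-1$. Then $\rho\ge h+1$, and $h=(1/(2\alpha)+o(1))L$ by Lemma~\ref{lem:distances}. Lemma~\ref{lem:john}, applied to the matrix from Lemma~\ref{lem:walk}(i), yields $\lambda_h\sqrt m\ge1/(h+1)$. By~\eqref{eq:lambda}, $m\ge n^{1/(2\alpha)-o(1)}$. This bounds $\adim_\alpha(G)$, and hence $\dim_\alpha(G)$, from below.

For the upper bounds, fix $\beta$ with $1\le\beta<\alpha$, and fix $0<\varepsilon<1/\beta$ so small that
\[
\frac{1+\varepsilon}{1/\beta-\varepsilon}<\alpha .
\]
Apply Lemma~\ref{lem:degree} with $D=\lceil L\rceil$. By Lemma~\ref{lem:distances}, the average distance in the image is at least $(1/\beta-\varepsilon-o(1))\,\bar d$. So $\Phi/(1+\varepsilon)$ has average distortion at most $\alpha$ for large~$n$. If $\diam(G)=(1+o(1))L$, we take $D=\diam(G)$ instead, and then $\Phi/(1+\varepsilon)$ has distortion at most~$\alpha$. In both cases the dimension is at most $n^{1/(2\beta)+o(1)}$. Since $\beta$ can be arbitrarily close to $\alpha$, the theorem follows.
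\end{proof}

\begin{corollary}\label{cor:random}
Fix $\Delta\ge3$ and $\alpha>1$. With probability tending to one, a uniformly random $\Delta$-regular graph $G$ on $n$ vertices has $\dim_\alpha(G)=n^{1/(2\alpha)+o(1)}$ and $\adim_\alpha(G)=n^{1/(2\alpha)+o(1)}$.
\end{corollary}
\begin{proof}
With probability tending to one, all eigenvalues of $G$ except the largest have absolute value at most $2\sqrt b+o(1)$, by Friedman's theorem~\cite{Fri}. In particular, $G$ is connected. With probability tending to one we also have $\diam(G)=(1+o(1))L$, by a theorem of Bollob\'as and Fernandez de la Vega~\cite{BV}. So Theorem~\ref{thm:ramanujan} applies.
\end{proof}

The embeddings of Matou\v{s}ek take values in $\ell_\infty^m$. No embedding of that kind can reach the exponent of Theorem~\ref{thm:ramanujan}.

\begin{theorem}\label{thm:linfty}
Fix $\Delta\ge3$ and $\alpha\ge1$. If the graphs in an almost Ramanujan sequence of degree $\Delta$ embed into $\ell_\infty^m$ with average distortion $\alpha$, then $m\ge n^{1/\alpha-o(1)}$.
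\end{theorem}
\begin{proof}
Let $D=\lceil3L\rceil$ and $h=\lfloor\bar d/\alpha\rfloor-2$. The distances in the image are at most $D$, and their average is at least $h+2$. Hence at least $n^2/D$ ordered pairs have image distance greater than $h+1$.

Consider one coordinate $g$ of the embedding. It is a $1$-Lipschitz function. If $g(u)-g(v)>h+1$ and $i=\lceil g(v)\rceil$, then $v\in P_i=\{g\le i\}$ and $u\in Q_i=\{g>i+h\}$. The index $i$ takes at most $D+1$ values, and $|P_i|\,|Q_i|\le\lambda_h^2n^2$ by Lemma~\ref{lem:walk}(ii). So at most $2(D+1)\lambda_h^2n^2$ ordered pairs satisfy $|g(u)-g(v)|>h+1$. Using Lemma~\ref{lem:distances} and~\eqref{eq:lambda}, we conclude that
\[
m\ge\frac1{2D(D+1)\lambda_h^2}=n^{1/\alpha-o(1)}.\qedhere
\]
\end{proof}

\section{Homogeneous Metric Spaces}\label{sec:homogeneous}

Let $H_\alpha(n)$ be the maximum of $\dim_\alpha(X)$ over all homogeneous metric spaces $X$ with at most $n$ points. We impose no condition on degrees, on the spectrum, or on the ratio of the largest to the smallest distance.

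\begin{theorem}\label{thm:homogeneous}
For every non-integer $\alpha>1$ there are $c_\alpha,C_\alpha>0$ such that, for all $n\ge2$,
\[
c_\alpha\,n^{1/\lfloor\alpha\rfloor}\ \le\ H_\alpha(n)\ \le\ C_\alpha\,n^{1/\lfloor\alpha\rfloor}\log^2n .
\]
\end{theorem}

The two inequalities come from Lemmas~\ref{lem:balanced} and~\ref{lem:cayley}. For the upper bound, small balls may now contain many points, so cones centered at all points do not form a sparse family. We therefore draw the centers from random samples of $k$ different densities, as in the constructions of Matou\v{s}ek~\cite{Mat96} and of Thorup and Zwick~\cite{TZ}. A cone with a distant center has a wide base, and the bases of the two cones for a pair must not overlap. The following elementary lemma shows that there is always enough room, provided that the two points may use different densities.

\begin{lemma}\label{lem:pairing}
Let $k\ge2$, let $0=r_0\le r_1\le\dots\le r_{k-1}<r_k=\infty$, and put $w_i=r_{i+1}-r_i$. For every $\delta>0$ there are $i,j\in\{0,\dots,k-1\}$ with $w_i,w_j>0$ such that
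\[
2(r_i+r_j)\le(k-1)\,\delta\qquad\text{and}\qquad w_i+w_j\ge\delta .
\]
\end{lemma}
\begin{proof}
For $t\ge0$, let $w(t)=w_i$, where $i$ is the index with $r_i\le t<r_{i+1}$. Put $M=(k-1)\delta/2$, and read $1/\infty$ as~$0$. Each of the $k-1$ bounded intervals $[r_i,r_{i+1})$ contributes at most one to $\int_0^\infty dt/w(t)$. Therefore
\[
\frac1M\int_0^M\Bigl(\frac1{w(t)}+\frac1{w(M-t)}\Bigr)\,dt\le\frac{2(k-1)}M=\frac4\delta .
\]
Choose $t\in[0,M]$ at which the integrand is at most $4/\delta$. Let $i$ and $j$ be the indices of the intervals that contain $t$ and $M-t$, respectively. Then $w_i,w_j>0$ and $r_i+r_j\le M$. If $w_i$ or $w_j$ is infinite, we are done. Otherwise, $4/(w_i+w_j)\le1/w_i+1/w_j\le4/\delta$.
\end{proof}

Call $X$ \emph{$K$-balanced} if $|B(x,r)|\le K\,|B(y,r)|$ for all $x,y\in X$ and $r\ge0$. Homogeneous spaces and distance-regular graphs are $1$-balanced.

\begin{lemma}\label{lem:balanced}
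Let $k\ge2$ be an integer and let $\alpha>k$. Every $K$-balanced metric space $X$ with $n$ points satisfies $\dim_\alpha(X)=O_{k,\alpha}(Kn^{1/k}\log^2n)$.
\end{lemma}
\begin{proof}
For $0\le j\le k-1$, let $r_j$ be the least $r\ge0$ such that $|B(x,r)|\ge n^{j/k}$ for all $x\in X$. Thus $r_0=0$. Put $r_k=\infty$, $w_j=r_{j+1}-r_j$, and $s=18Kn^{1/k}\ln n$.

\medskip\noindent\textbf{Claim 1.} For each $0\le j\le k-1$ there is a set $S_j\subseteq X$ such that every $x\in X$ has
\begin{enumerate}
\item[(a)] at least one point of $S_j$ at distance at most $r_j$, and
\item[(b)] at most $s$ points of $S_j$ at distance less than $r_{j+1}$.
\end{enumerate}

\noindent\emph{Proof of Claim 1.}
First, at most $Kn^{(j+1)/k}$ points of $X$ are at distance less than $r_{j+1}$ from~$x$. This is trivial for $j=k-1$. For $j<k-1$, these points form a ball $B(x,r)$ with $r<r_{j+1}$. By the minimality of $r_{j+1}$, some $y$ has $|B(y,r)|<n^{(j+1)/k}$, and the bound follows because $X$ is $K$-balanced.

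Now put each point into $S_j$ independently with probability $\min\{1,3n^{-j/k}\ln n\}$. For a fixed $x$, property~(a) fails with probability at most $n^{-3}$. The number of points in~(b) has mean at most $s/6$. By Chernoff's bound, it exceeds $s$ with probability at most $2^{-s}\le n^{-3}$. Since $2n\cdot n^{-3}<1$, a suitable set exists. This proves the claim.

\medskip
Fix an integer $N\ge2$ and a real $\varepsilon>0$, depending only on $k$ and $\alpha$, such that
\begin{equation}\label{eq:parameters}
\frac{1-1/N}{k}-\varepsilon\ \ge\ \frac{1+\varepsilon}{\alpha}.
\end{equation}
Let $\mathcal G$ consist of the following cones:
\begin{itemize}
\item $\kappa_{c,\,r_j+tw_j/N}$, for $0\le j\le k-2$, $c\in S_j$, and $t\in\{0,\dots,N\}$;
\item $\kappa_{c,\,\diam(X)}$, for $c\in S_{k-1}$.
\end{itemize}
Every cone that comes from $S_j$ has radius at most $r_{j+1}$. So by~(b), the family $\mathcal G$ is $k(N+1)s$-sparse.

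\medskip\noindent\textbf{Claim 2.} For all $u\ne v$ there is a $1$-Lipschitz function $f=g-g'$, with $g,g'\in\mathcal G\cup\{0\}$, such that $|f(u)-f(v)|\ge(1-1/N)\,d(u,v)/k$.

\medskip\noindent\emph{Proof of Claim 2.}
Put $\ell=d(u,v)$ and $\delta=\ell/k$. Lemma~\ref{lem:pairing} gives indices $i,j$ with
\begin{equation}\label{eq:room}
2r_i+2r_j+\delta\le\ell\qquad\text{and}\qquad w_i+w_j\ge\delta .
\end{equation}
By symmetry we may assume that $w_i\ge w_j>0$. By~(a), there are $c\in S_i$ and $c'\in S_j$ with $d(u,c)\le r_i$ and $d(v,c')\le r_j$. Then $d(v,c)\ge\ell-r_i\ge r_i+\delta$, and likewise $d(u,c')\ge r_j+\delta$. There are two cases.

\emph{Case 1: $w_i\ge\delta$.}
One cone suffices. If $i=k-1$, take $f=\kappa_{c,\diam(X)}$. Then $f(u)-f(v)=d(v,c)-d(u,c)\ge\delta$. If $i<k-1$, take $f=\kappa_{c,r_{i+1}}$. Then $f(u)\ge w_i$ and $f(v)\le w_i-\delta$.

\emph{Case 2: $w_i<\delta$.}
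Both $w_i$ and $w_j$ are finite, so $i,j\le k-2$. By~\eqref{eq:room} we have $0<\delta-w_i\le w_j$. Let $a$ be the largest integer multiple of $w_j/N$ that is at most $\delta-w_i$. Then $0\le a\le w_j$. Since $w_j<\delta$, we also have
\[
(1-1/N)\,\delta\le w_i+a\le\delta .
\]
Put $R=r_i+w_i$ and $R'=r_j+a$, and let $f=\kappa_{c,R}-\kappa_{c',R'}$. Both cones belong to $\mathcal G$. By~\eqref{eq:room},
\[
R+R'\le r_i+r_j+\delta\le\ell-r_i-r_j\le d(c,c'),
\]
so $f$ is $1$-Lipschitz by Observation~\ref{obs:cones}. The first cone vanishes at $v$ because $d(v,c)\ge r_i+\delta\ge R$. The second vanishes at $u$ because $d(u,c')\ge r_j+\delta\ge R'$. Hence $f(u)\ge w_i$ and $f(v)\le-a$, which proves the claim.

\medskip
Apply Lemma~\ref{lem:sparse} to $\mathcal G$ and to the functions from Claim~2. We obtain a map $\Phi$ into a normed space of dimension $O(kNs\,\varepsilon^{-2}\log n)=O_{k,\alpha}(Kn^{1/k}\log^2n)$. By~\eqref{eq:parameters}, the map $\Phi/(1+\varepsilon)$ has distortion at most~$\alpha$.
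\end{proof}

We turn to the lower bound. Matou\v{s}ek~\cite{Mat96} doubles the vertices of a graph of large girth, so that the two copies of each vertex are far apart. We keep this feature. With Lemma~\ref{lem:john} in place of his counting argument, however, short cycles do no harm. This lets us use the Cayley graph of a BCH code, a known source of small eigenvalues~\cite{AlonRoichman}, extended by one coordinate. We need the following character sum estimate, in which $\Tr\colon\F_q\to\F_2$ is the trace.

\begin{theorem}[{Weil; see~\cite[Theorem~5.38]{LN}}]\label{thm:weil}
Let $q$ be a power of two, and let $P\in\F_q[t]$ have odd degree. Then $\bigl|\sum_{t\in\F_q}(-1)^{\Tr P(t)}\bigr|\le(\deg P-1)\sqrt q$.
\end{theorem}

\begin{lemma}\label{lem:cayley}
Let $k\ge1$ be an integer, and let $q>4k^2$ be a power of two. There is a connected Cayley graph $G$ on $4q^k$ vertices such that, for all $1\le\alpha<k+1$,
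\[
\dim_\alpha(G)\ge\Bigl(1-\frac\alpha{k+1}\Bigr)^2\frac q{4k^2}.
\]
\end{lemma}
\begin{proof}
Let $G$ be the Cayley graph of the additive group $\F_2\times\F_q^k\times\F_2$ with the $q$ generators
\[
p(t)=\bigl(1,\ t,\ t^3,\ \dots,\ t^{2k-1},\ \Tr(t^{2k+1})\bigr),\qquad t\in\F_q .
\]
Let $T$ be its normalized adjacency matrix, and let $z=(0,\dots,0,1)$.

The eigenvectors of $T$ are the characters
\[
(x_0,x_1,\dots,x_k,x_{k+1})\mapsto(-1)^{\sigma x_0+\Tr(a_1x_1+\dots+a_kx_k)+\tau x_{k+1}},
\]
where $\sigma,\tau\in\F_2$ and $a_1,\dots,a_k\in\F_q$. The corresponding eigenvalue is
\[
\frac{(-1)^\sigma}q\sum_{t\in\F_q}(-1)^{\Tr P(t)},\qquad\text{where }P(t)=\tau t^{2k+1}+\sum_{i=1}^ka_it^{2i-1}.
\]
If $P\ne0$, then its absolute value is at most $\lambda=2k/\sqrt q<1$ by Theorem~\ref{thm:weil}. If $P=0$, then it equals $(-1)^\sigma$. So the eigenvalue $1$ is simple, and $G$ is connected. Every function with $\varphi(x+z)=-\varphi(x)$ for all $x$ is a combination of characters with $\tau=1$. Such a function therefore satisfies $\norm{T\varphi}_2\le\lambda\norm\varphi_2$.

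Next we show that $d(0,z)\ge2k+2$. Suppose that $z$ is a sum of at most $2k+1$ generators. After cancelling repeated terms, we have $z=\sum_{t\in S}p(t)$ for a nonempty set $S\subseteq\F_q$ with $|S|\le2k+1$. The first coordinate shows that $|S|$ is even. The next $k$ coordinates show that $\sum_{t\in S}t^i=0$ for all odd $i\le2k-1$. Squaring is additive in $\F_q$, so $\sum_{t\in S}t^i=0$ for all $0\le i\le2k$, where $0^0=1$. But the vectors $(1,t,\dots,t^{2k})$ with $t\in S$ are linearly independent by Vandermonde's determinant. This is a contradiction.

Finally, let $\Phi$ embed $G$ with distortion $\alpha$ into an $m$-dimensional normed space. Put
\[
\Phi'(x)=\tfrac12\bigl(\Phi(x)-\Phi(x+z)\bigr).
\]
Translation by $z$ is an isometry, so $\Phi'$ is $1$-Lipschitz. Moreover, $\Phi'(x+z)=-\Phi'(x)$ and $\norm{\Phi'(x)}\ge(k+1)/\alpha$ for all~$x$. Lemma~\ref{lem:john}, applied to $\Phi'$ with $h=1$, gives $\lambda\sqrt m\ge1-\alpha/(k+1)$, as required.
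\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homogeneous}]
Let $k=\lfloor\alpha\rfloor$, so that $k<\alpha<k+1$. The upper bound follows from the Fr\'echet embedding if $k=1$, and from Lemma~\ref{lem:balanced} with $K=1$ if $k\ge2$.

For the lower bound we may assume that $n$ is large, since $H_\alpha(n)\ge1$. Let $q$ be the largest power of two with $4q^k\le n$. Then $q>\frac12(n/4)^{1/k}$. Cayley graphs are homogeneous, so Lemma~\ref{lem:cayley} gives $H_\alpha(n)\ge c_\alpha n^{1/k}$.
\end{proof}

\section{Conclusion}

The dimension exponent is $1/(2\alpha)$ for random regular graphs and, under average distortion, for all Ramanujan graphs of fixed degree. For the worst homogeneous spaces it is $1/\lfloor\alpha\rfloor$ at every non-integer distortion. Our arguments leave the following questions open.
\begin{itemize}
\item Does every $n$-point metric space satisfy $\dim_\alpha(X)\le n^{1/\lfloor\alpha\rfloor+o(1)}$ for non-integer $\alpha$? By Lemma~\ref{lem:balanced}, a counterexample must have two balls of equal radius whose sizes differ by a factor $n^{\Omega(1)}$.
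\item What is $H_k(n)$ for an integer $k\ge2$? Our bounds place its exponent between $1/k$ and $1/(k-1)$.
\item Is the constant $1/2$ of Theorem~\ref{thm:ramanujan} the worst case for average distortion over all metric spaces, as $\alpha\to\infty$?
\end{itemize}

\end{document}
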